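\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{algo}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Par}{\mathsf P}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sx}{\mathsf x}
\newcommand{\sz}{\mathsf z}
\newcommand{\sss}{\mathsf s}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\val}{val}
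\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\GOE}{GOE}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Reaching the algorithmic threshold of spin glasses\\ under strong contamination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that optimizes a mean-field spin glass as well as approximate message passing (AMP) does, even when a constant fraction of \emph{all} coefficients has been overwritten.
Let $H$ be a mixed $p$-spin Hamiltonian on $\{\pm1\}^n$ with no external field, and let an adversary who sees $H$ replace any $\eps$-fraction of its coefficients by arbitrary numbers.
From the corrupted coefficients alone, we find $\sigma$ with $H(\sigma)/n\ge\ALG-\eps^{\Omega(1)}-n^{-\Omega(1)}$, where $\ALG$ is the conjectured limit of efficient algorithms on \emph{uncorrupted} inputs.
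For the Sherrington--Kirkpatrick model this is the true optimum, and we obtain the same guarantee for Max-Cut in random graphs of large degree.
Earlier robust algorithms for these problems required a quadratic objective and corruptions confined to a principal minor.
Our algorithm is a Gaussian random walk whose covariances are chosen by a semidefinite program from a Wick-ordered Hessian.
We also show that randomly initialized AMP with odd denoisers tolerates $\eps n^2$ corrupted entries, whereas $O(n^{3/2})$ entries suffice to defeat a fixed initialization or to erase a planted spike.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem in average-case optimization is to maximize a polynomial with independent random coefficients over the hypercube.
In degree two this is the Sherrington--Kirkpatrick (SK) model, which also governs Max-Cut in random graphs of large degree~\cite{DMS17}.
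In higher degree it is the mixed $p$-spin model.

The best known algorithms for this problem are Approximate Message Passing (AMP) algorithms~\cite{Mon19,EMS21}.
Their limiting value is a constant $\ALG$ given by a variant of the Parisi formula.
No efficient algorithm is expected to do better, and for even models this has been proved for all Lipschitz algorithms~\cite{HS22}.

AMP is sensitive to perturbations of its input.
Ivkov and Schramm showed how to repair it, for quadratic objectives, when an adversary rewrites a small \emph{principal minor} of the input matrix: first in pure noise models such as SK~\cite{IS24,IS25}, and then in spiked models~\cite{IS26}.
The usual adversary of robust statistics is much stronger.
Under \emph{strong contamination}, it may rewrite any $\eps$-fraction of the entries.

That model has appeared to be out of reach.
In degree $p$, the adversary can shift the objective at any chosen point by $\eps n^{(p+1)/2}$ without creating a single large entry, while the optimum is only of order $n$.
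Moreover, \cite[Observation 1.11]{IS24} shows that after $O(n^{3/2})$ changes to a random matrix $X$, it is information-theoretically impossible to estimate even the first AMP iterate $X\vec1$.
This is the reason for the principal minor restriction.
The case of an \emph{oblivious} adversary who corrupts a constant fraction of entries is posed as an open problem in~\cite{IS26}.

The main contribution of this work is to show that the full value $\ALG$ can nevertheless be reached under strong contamination, in every degree, with a loss polynomial in $\eps$.
The adversary can spoil any one solution.
It cannot spoil most of a well-spread distribution over solutions, and we show how to sample from such a distribution using only the corrupted input.

\subsection{Setup \& Definitions}

\subsubsection{Spin glass model}

\begin{definition}[Mixed $p$-spin model]
Fix $c_2,\dots,c_P\ge0$, not all zero, and let $\xi(t)=\sum_{p=2}^Pc_p^2t^p$.
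An \emph{array} is a tuple $A=(A^{(2)},\dots,A^{(P)})$ with $A^{(p)}\in(\R^n)^{\otimes p}$. Its Hamiltonian and its norm are
\[
H_A(x)=\sum_{p=2}^P c_p\,n^{-(p-1)/2}\ip{A^{(p)},x^{\otimes p}},\qquad \tn{A}^2=\sum_{p=2}^Pn^{-p}\|A^{(p)}\|_F^2 .
\]
Throughout, $G$ is an array of independent standard Gaussians and $H=H_G$.
\end{definition}

\begin{definition}[Algorithmic threshold]
For a step function $\gamma:[0,1)\to[0,\infty)$, let $\Phi_\gamma$ be the Cole--Hopf solution of
\[
\partial_t\Phi+\tfrac12\xi''(t)\left(\partial_x^2\Phi+\gamma(t)(\partial_x\Phi)^2\right)=0,\qquad\Phi(1,x)=|x|,
\]
and let $\Par(\gamma)=\Phi_\gamma(0,0)-\frac12\int_0^1t\,\xi''(t)\gamma(t)\,dt$. We set $\ALG=\inf_\gamma\Par(\gamma)$.
\end{definition}

This is the threshold of El Alaoui, Montanari and Sellke~\cite{EMS21}, whose functional is the continuous extension of $\Par$.
Restricting the infimum to nondecreasing $\gamma$ gives $\OPT=\lim_n\frac1n\E\max_{\sigma\in\{\pm1\}^n}H(\sigma)$~\cite{AC17}.

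\begin{example}[SK model]\label{eg:sk}
If $\xi(t)=t^2/2$, then $H(x)=\frac12x^\top Xx$, where $X\sim\GOE(n)$ has off-diagonal variance $1/n$. Here $\OPT=\Par_*\approx0.763$.
One has $\ALG=\OPT$ whenever the nondecreasing minimizer is strictly increasing~\cite{EMS21}.
For SK this was recently proved by Chen~\cite[Theorem 1.3]{Che26}; see also~\cite{Lop26}.
We use it only to write $\Par_*$ in place of $\ALG$ in Corollary~\ref{cor:sk} and Theorem~\ref{thm:cut}.
\end{example}

\subsubsection{Approximate Message Passing}

\begin{definition}[Odd AMP algorithm]\label{def:amp}
Let $B\ge1$, and let $f_t,h_t:\R^{t+1}\to\R$ be odd and $B$-Lipschitz.
On a symmetric matrix $X$ and a seed $g\sim N(0,I_n)$, the \emph{odd AMP algorithm} computes
\[
u^0=g,\qquad u^{t+1}=Xf_t(u^0,\dots,u^t)+h_t(u^0,\dots,u^t),
\]
with $f_t,h_t$ applied coordinate-wise. The term $h_t$ accommodates the Onsager correction with its deterministic coefficients. We write $u^T(X,g)$ for the output.
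\end{definition}

\subsubsection{Corruption model}

\begin{definition}[$\eps$-contamination]
An array $Y$ is an \emph{$\eps$-contamination} of $G$ if $Y^{(p)}$ and $G^{(p)}$ differ in at most $\eps n^p$ entries for each $p$.
For symmetric matrices we require that $Y$ be symmetric and differ from $X$ in at most $\eps n^2$ entries.
\end{definition}

The adversary knows $G$ and the algorithm, and is computationally unbounded.
As usual for randomized algorithms, the coins are tossed after the input is fixed.
This model includes principal minor corruptions, corruptions of entire rows, and oblivious corruptions.

\subsection{Results}

Our main theorem is the following.

\begin{theorem}[$\ALG$ is robustly achievable]\label{thm:main}
For every $\xi$ there is a constant $C$ such that, for every $\delta\in(0,\frac12)$, there is a randomized algorithm running in time $(n/\delta)^{C}$ with the following guarantee.
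If $\eps\le\delta^C$ and $n\ge\delta^{-C}$, then with probability $1-e^{-n/C}$ over $G$, on \emph{every} $\eps$-contamination $Y$ of $G$ its output $\sigma\in\{\pm1\}^n$ satisfies
\[
\E\left(\ALG-\tfrac1nH_G(\sigma)\right)_+\le\delta ,
\]
where the expectation is over the coins of the algorithm.
\end{theorem}

The output is evaluated on the uncorrupted Hamiltonian, which the algorithm never sees.\footnote{We count operations on real numbers. The algorithm contains a table of $\delta^{-O(1)}$ numbers that depends only on $\xi$ and $\delta$. It plays the role of the precomputed solution of the Parisi PDE in~\cite{Mon19,EMS21,JSS24}.}
The same holds on the sphere (Remark~\ref{rem:sphere}).
Markov's inequality and Example~\ref{eg:sk} give a robust approximation scheme for SK.

\begin{corollary}[Robust SK]\label{cor:sk}
Let $X\sim\GOE(n)$ and $n\ge\delta^{-C}$. With high probability, given any $\delta^C$-contamination of $X$, we can in time $(n/\delta)^C$ find $\sigma\in\{\pm1\}^n$ such that $\frac12\sigma^\top X\sigma\ge(\Par_*-\delta)n$ with probability at least $1-\delta$.
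\end{corollary}

In degree two the entries need be neither Gaussian nor dense.

\begin{theorem}[Robust Max-Cut]\label{thm:cut}
For every $\delta\in(0,\frac12)$ there are $\eps=\delta^{O(1)}$, $d_0<\infty$, and a randomized polynomial-time algorithm with the following guarantee.
Let $A$ be an Erd\H{o}s--R\'enyi graph with edge probability $d/n$, where $d_0\le d\le n/2$, and let $e(A)$ be its number of edges.
With high probability, given $d$ and any graph obtained from $A$ by at most $\eps dn$ insertions and deletions, the algorithm finds a cut whose expected size in $A$ is at least
\[
\tfrac12e(A)+\tfrac12(\Par_*-\delta)\,n\sqrt{d(1-d/n)} .
\]
\end{theorem}

For large constant $d$, the constant $\Par_*$ is optimal even without corruptions~\cite{DMS17}.
Note that the budget $\eps dn$ can be far larger than the entire advantage $\Theta(n\sqrt d)$ of the maximum cut over a random one.

Finally, when AMP is randomly initialized we can recover the iterates themselves.

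\begin{theorem}[Robust odd AMP]\label{thm:amp}
Let $X\sim\GOE(n)$ and $\frac1n\le\eps\le\frac12$.
There is a pre-processing map $Y\mapsto\widehat Y$, which clips the entries and then the eigenvalues, such that with high probability, for every $\eps$-contamination $Y$ of $X$ and every odd AMP algorithm,
\[
\E_g\,\tfrac1n\|u^T(\widehat Y,g)-u^T(X,g)\|_2^2\le CT^2(5B)^{2T}\cdot\eps\log\tfrac1\eps .
\]
\end{theorem}

\subsection{Discussion}

Theorem~\ref{thm:amp} shows that the obstruction of~\cite{IS24} depends on the adversary being able to predict the vectors on which $X$ will act.
Once they are unpredictable, the null model tolerates a constant fraction of corruptions, oblivious or not.
Ivkov and Schramm~\cite{IS26} also ask whether a planted spike makes these two adversaries easier to handle.
It does not.

\begin{observation}[Planted models break at $n^{3/2}$]
Let $X=\frac\lambda nvv^\top+\GOE(n)$ with $v$ uniform in $\{\pm1\}^n$ and $\lambda$ fixed.
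By changing $O(\lambda n^{3/2})$ entries, an adversary who sees $(v,X)$ can make $Y$ independent of $v$.
With the same budget, an oblivious adversary can force $\frac1n\E\ip{\hat v,v}^2\le\frac12+o(1)$ for every unit vector estimator $\hat v(Y)$, however large $\lambda$ is.
\end{observation}

\begin{proof}
Off-diagonal entries have laws $N_\pm=N(\pm\frac\lambda n,\frac1n)$, whose total variation distance is $\alpha\le\lambda/\sqrt n$.
The first adversary maximally couples each $N_-$ entry to an $N_+$ entry.
The second draws an independent copy $v'$ of $v$, and with probability $\frac{\alpha}{1+\alpha}$ overwrites entry $ij$ by a sample from $\nu_{v'_iv'_j}$, where $\nu_\pm=(N_\pm-N_\mp)_+/\alpha$.
Since $N_++\alpha\nu_-=N_-+\alpha\nu_+$, the law of $Y$ is symmetric in $(v,v')$. These two vectors are nearly orthogonal, and the bound follows.
\end{proof}

A polynomial loss in $\eps$ is also unavoidable.
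If each coefficient is resampled with probability $\eps/2$, then $\E[G\mid Y]=(1-\frac\eps2)Y$, so no algorithm has expected value above $(1-\frac\eps2)\OPT+o(1)$.
For SK, the optimal loss therefore lies between $\Omega(\eps)$ and $\eps^{\Omega(1)}$.

Our algorithm builds on several earlier ones.
Hessian ascent is due to Subag~\cite{Sub21}, on the sphere.
Jekel, Sandhu and Shi~\cite{JSS24} brought it to the uncorrupted SK model, using Gaussian steps whose covariance is a resolvent with a controlled diagonal; Lemma~\ref{lem:mean} follows that idea.
Walks with spectrally bounded Gaussian steps are the ``high-entropy step'' processes of Sandhu and Shi~\cite{SS24}, who study sum-of-squares certificates for their value on the sphere.
Choosing the covariance of a walk by semidefinite programming goes back to Bansal~\cite{Ban10}.
The martingale description of $\ALG$ comes from~\cite{EMS21}.
To our knowledge, none of these methods was known to tolerate strong contamination, and there was no algorithm reaching $\ALG$ in degree $p\ge3$ with any constant rate of adversarial corruption.

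Even for $\eps=0$, Theorem~\ref{thm:main} does not need the assumption in~\cite{EMS21} that the infimum defining $\ALG$ is attained, and it depends polynomially on $1/\delta$ for every $\xi$.
For uncorrupted SK, a fully polynomial algorithm was recently given in~\cite{HCKO26}.

We leave several questions open. We have not tried to optimize the exponent of $\eps$, and for $p\ge3$ we treat only Gaussian coefficients.
We also do not treat external fields. With a field, good solutions share a predictable component that the adversary can attack, and we expect the robust threshold to be strictly smaller than the uncorrupted one.

\subsection{Technical Overview}

\subsubsection{Spread-out solutions}

Consider SK. After we clip large entries, the corruption $E=Y-X$ satisfies $\|E\|_F^2=\widetilde O(\eps n)$.
This says nothing useful about $x^\top Ex$ for a fixed $x$.
But if $x$ is random with $\E\|x\|_2^2\le n$ and $\E xx^\top\preceq LI$, then
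\[
|\E\,x^\top Ex|\le\|E\|_F\,\|\E xx^\top\|_F=\widetilde O(\sqrt{L\eps})\,n .
\]
So we want a distribution over near-optimal points whose second moment is bounded independently of $n$.

We build it as a walk from the origin.
A one-dimensional \emph{schedule} prescribes the step size $s(i)$ of each coordinate from that coordinate's own history.
The input is used only to choose the \emph{correlation matrix} $R\preceq LI$ of the next step.
Each coordinate therefore follows the schedule exactly, whatever the adversary does, and this takes the place of state evolution.
We choose $R$ to maximize the second-order gain, which is a semidefinite program.
We prove that its value is at least the gain of one step of incremental AMP, up to an error $L^{-\Omega(1)}$, simultaneously at all points and for all step sizes.

\subsubsection{Estimating the Hessian}

In higher degree, the Hessian of the corrupted polynomial can be far from the true one.
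For example, when $p=4$, adding $A\otimes I$ to the tensor changes only $n^3$ entries, but adds $n^{-3/2}\|x\|_2^2\,x^\top Ax$ to the objective.
This is a full-strength quadratic Hamiltonian of the adversary's choosing.

We remove such terms by \emph{Wick ordering} the corrupted polynomial with respect to the covariance $Q$ that the walk has accumulated.
In the example, this replaces $\|x\|_2^2$ by $\|x\|_2^2-\tr Q$, which is of order $\sqrt n$.
In general, it turns the error in the Hessian into a martingale whose second moment is controlled by the Frobenius norm of the corruption alone.
In particular, we never have to certify a tensor injective norm.
On the true Hamiltonian, Wick ordering has a negligible effect.

\section{Preliminaries}

Constants $C,c>0$ depend only on $\xi$ and may change from line to line, and we assume $n\ge C$.
For $x\in\R^n$ we use the normalized norms $|x|_1=\frac1n\sum_i|x_i|$ and $|x|_2=\|x\|_2/\sqrt n$.
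We write $\clip_\tau$ for entrywise projection onto $[-\tau,\tau]$.
We use Gaussian concentration, the Gaussian Poincar\'e inequality, the Efron--Stein inequality and Talagrand's convex concentration inequality in their standard forms~\cite{BLM13}.

\subsection{Regularity of the Hamiltonian}

\begin{proposition}[Regularity]\label{prop:reg}
Fix $\eps\le\frac12$ and let $\rho(x)=(1+|x|_2)^P$. With probability $1-e^{-cn}$, the following hold for all $x\in\R^n$.
\begin{itemize}
\item[(a)] For $r\ge0$ and all vectors $u_k$: $\ |\nabla^rH(x)[u_1,\dots,u_r]|\le C\rho(x)\,n^{1-r/2}\prod_k\|u_k\|_2$.
\item[(b)] For $l\ge1$ and all matrices $A_k$: $\ |\ip{\nabla^{2l}H(x),A_1\otimes\dots\otimes A_l}|\le C\rho(x)\,n^{3/2-l}\prod_k\|A_k\|_F$.
\item[(c)] If $y\in[-1,1]^n$ and $\sigma$ has independent $\pm1$ entries with $\E\sigma=y$, then $\E|H(\sigma)-H(y)|\le C\sqrt{n\log n}$.
\item[(d)] With $\tau=2\sqrt{\log(1/\eps)}$, every $\eps$-contamination $Y$ satisfies $\tn{\clip_\tau Y-G}^2\le C(\eps\log\frac1\eps+\frac1n)$.
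\end{itemize}
\end{proposition}

We prove this in Appendix~\ref{app:reg}.

\subsection{Wick ordering}

For a symmetric matrix $Q$ and a polynomial $F$ on $\R^n$, let
\[
\Delta_Q=\sum_{a,b}Q_{ab}\,\partial_a\partial_b,\qquad F^Q=e^{-\Delta_Q/2}F=\sum_{k\ge0}\frac{(-1/2)^k}{k!}\Delta_Q^kF .
\]
The sum is finite. The map $F\mapsto F^Q$ is linear, commutes with derivatives, and satisfies $(F^Q)^{Q'}=F^{Q+Q'}$.
For $u\sim N(0,\Sigma)$,
\begin{equation}\label{eq:heat}
\E F(x+u)=e^{\Delta_\Sigma/2}F(x),\qquad\text{and hence}\qquad\E F^\Sigma(x+u)=F(x).
\end{equation}

\subsection{Schedules}

\begin{definition}[Schedule]
Let $\omega=(\theta,\sz_1,\dots,\sz_J)$ have independent components, where $\theta$ takes finitely many values and $\sz_j\sim N(0,1)$.
A \emph{schedule} consists of the law of $\theta$ and functions $\sss_j=\sss_j(\theta,\sz_1,\dots,\sz_{j-1})\in[0,1]$.
Put $\sx_j=\sum_{k\le j}\sss_k\sz_k$ and $q_j=\E\sx_j^2$.
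The schedule is \emph{$\delta$-good} if $\sx_J$ has a symmetric law, $\E(\sx_J-\clip_1\sx_J)^2\le\delta^2$, and
\begin{equation}\label{eq:good}
\sum_{j=1}^J\sqrt{\xi''(q_{j-1})}\cdot\E[\sss_j]\cdot\sqrt{\E[\sss_j^2]}\ \ge\ \ALG-\delta .
\end{equation}
\end{definition}

For $\delta\le1$, a $\delta$-good schedule has $q_j\le q_J\le4$.

\begin{proposition}[Short schedules exist]\label{prop:schedule}
For every $\delta\in(0,\frac12)$ there is a $\delta$-good schedule with $J\le\delta^{-C}$, whose functions can be evaluated in time $\delta^{-C}$ from a table of $\delta^{-C}$ numbers.
\end{proposition}

We prove this in Appendix~\ref{app:schedule}.

\subsection{The step semidefinite program}

For $L\ge1$, a symmetric matrix $W$, and $s\in[0,1]^n$ with $S=\diag(s)$, define
\[
\mathcal R_L=\{R:\ 0\preceq R\preceq LI,\ R_{ii}=1\ \forall i\},\qquad \val_L(W,s)=\max_{R\in\mathcal R_L}\tfrac1n\ip{W,SRS}.
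\]
Every $\Sigma=SRS$ with $R\in\mathcal R_L$ satisfies
\begin{equation}\label{eq:sigma}
0\preceq\Sigma\preceq LI,\qquad\tr\Sigma\le n,\qquad\|\Sigma\|_F\le\sqrt{Ln}.
\end{equation}
Thus $\val_L(\cdot,s)$ is convex, $1$-Lipschitz in operator norm, and $\sqrt{L/n}$-Lipschitz in Frobenius norm.
The next two statements are proved in Appendix~\ref{app:sdp}. In both, $b\in(0,\frac12]$ and $L=5b^{-7}$.

\begin{lemma}[Value on a Wigner matrix]\label{lem:mean}
Let $W$ be symmetric with zero diagonal and independent entries above the diagonal, with $\E W_{ij}=0$, $\E W_{ij}^2=\frac1n$ and $\E W_{ij}^4\le\frac\kappa n$. Then for every $s\in[0,1]^n$,
\[
\E\val_L(W,s)\ge2|s|_1|s|_2-Cb-b^{-C}\sqrt\kappa .
\]
\end{lemma}

\begin{proposition}[Value on all Hessians]\label{prop:sdp}
If $n\ge b^{-C}$, then with probability $1-e^{-cn}$, for all $|x|_2\le3$ and all $s\in[0,1]^n$,
\[
\val_L(\nabla^2H(x),s)\ge2\sqrt{\xi''(|x|_2^2)}\;|s|_1|s|_2-Cb .
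\]
\end{proposition}

\section{Making Spin Glass Optimization Robust to Strong Contamination}

In this section we prove a statement stronger than Theorem~\ref{thm:main}: the algorithm tolerates every perturbation of small Frobenius norm.

\begin{theorem}[Robustness in Frobenius norm]\label{thm:frob}
Let $\delta\in(0,\frac12)$ and $n\ge\delta^{-C}$. With probability $1-e^{-cn}$ over $G$, for every array $Y$, the output of Algorithm~\ref{alg} satisfies
\[
\E\left(\ALG-\tfrac1nH(\sigma)\right)_+\le C\delta+\delta^{-C}\tn{Y-G}.
\]
\end{theorem}

Theorem~\ref{thm:main} follows by running the algorithm on $\clip_\tau Y$ with a constant multiple of $\delta$, and applying Proposition~\ref{prop:reg}(d) with $\eps$ a large enough power of $\delta$.

\begin{algo}[Wick-ordered SDP walk]\label{alg}\ \\
\textbf{Input:} An array $Y$ and an accuracy $\delta$.

\noindent\textbf{Operation:}
\begin{itemize}
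\item Take the schedule of Proposition~\ref{prop:schedule}, and set $b=\delta/J$ and $L=5b^{-7}$. Set $x_0=0$ and $Q_0=0$, and draw independent copies $\theta(1),\dots,\theta(n)$ of $\theta$.
\item For $j=1,\dots,J$:
\begin{itemize}
\item Set $s_j(i)=\sss_j(\theta(i),z_1(i),\dots,z_{j-1}(i))$ for $i\in[n]$, and $S_j=\diag(s_j)$.
\item Compute the Wick-ordered Hessian $\widehat W_j=\nabla^2H_Y^{Q_{j-1}}(x_{j-1})$.
\item Find $R_j\in\mathcal R_L$ maximizing $\ip{\widehat W_j,S_jR_jS_j}$, and set $\Sigma_j=S_jR_jS_j$.
\item Draw $z_j\sim N(0,R_j)$. Set $x_j=x_{j-1}+S_jz_j$ and $Q_j=Q_{j-1}+\Sigma_j$.
\end{itemize}
\item Let $y=\clip_1x_J$.
\end{itemize}
\textbf{Output:} Independent signs $\sigma_i$ with $\E\sigma_i=y_i$.
\end{algo}

\textbf{In Sections~\ref{sec:coord}--\ref{sec:energy}, $G$ and $Y$ are fixed, expectations are over the coins, and $\Lambda$ denotes any quantity bounded by $\delta^{-C}$.}
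Let $\mathcal F_j$ be generated by the $\theta(i)$ and $z_1,\dots,z_j$.
Note that $R_j$, $\Sigma_j$ and $Q_j$ are $\mathcal F_{j-1}$-measurable.

\subsection{The coordinates follow the schedule}\label{sec:coord}

\begin{lemma}[Law of the coordinates]\label{lem:coord}
For every input, each $\omega(i)=(\theta(i),z_1(i),\dots,z_J(i))$ has the law of $\omega$.
Moreover, for every square-integrable $\phi$, the vector $(\phi(\omega(i)))_{i\le n}$ has covariance at most $L\Var(\phi(\omega))\cdot I$.
\end{lemma}

\begin{proof}
Since $R_j$ has unit diagonal, $z_j(i)$ is standard Gaussian given $\mathcal F_{j-1}$. This proves the first claim.

Write $\phi-\E\phi=d_0+\dots+d_J$ for the martingale decomposition that reveals $\theta,\sz_1,\dots,\sz_J$ in order, and let $D_j=(d_j(\omega(i)))_{i\le n}$.
The vectors $D_j$ are martingale differences for $(\mathcal F_j)$, so their covariances add.
The coordinates of $D_0$ are independent.
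For $j\ge1$, condition on $\mathcal F_{j-1}$ and expand $D_j(i)=\sum_{m\ge1}a_m(i)\,\mathsf h_m(z_j(i))$ in orthonormal Hermite polynomials.
By the Schur product theorem, the entrywise powers of $R_j$ satisfy $R_j^{\circ m}\preceq(LI)\circ R_j^{\circ(m-1)}=LI$. Therefore
\[
\E[D_jD_j^\top\mid\mathcal F_{j-1}]=\sum_{m\ge1}\diag(a_m)\,R_j^{\circ m}\diag(a_m)\preceq L\diag\Big(\sum_{m\ge1}a_m^2\Big).
\]
The expectation of the right side is $L\,\E[d_j^2]\cdot I$. Summing over $j$ finishes the proof.
\end{proof}

Since $\sss_j\le1$, each fixed moment of $\sx_j$ is at most $\Lambda$. By Jensen's inequality,
\begin{equation}\label{eq:rho}
\E\rho(x_j)^2\le\Lambda\qquad\text{for all }j\le J.
\end{equation}

\subsection{Robust estimation of the Hessian}

The following bound holds even though the covariances are chosen adaptively, and may depend on $F$.

\begin{lemma}[Wick-ordered polynomials stay small]\label{lem:wick}
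For every input and every polynomial $F$,
\[
\E\big[F^{Q_j}(x_j)^2\big]\le\sum_{r\ge0}\frac{(jL)^r}{r!}\|\nabla^rF(0)\|_F^2 .
\]
\end{lemma}

\begin{proof}
Define $N_a(F;x)=\sum_{r\ge0}\frac{a^r}{r!}\|\nabla^rF(x)\|_F^2$, so that $N_0(F;x)=F(x)^2$.
Let $u=\Sigma^{1/2}g$, where $g$ is standard Gaussian and $0\preceq\Sigma\preceq LI$.
Parseval's identity for Hermite expansions reads $\E f(g)^2=\sum_r\frac1{r!}\|\E\nabla^rf(g)\|_F^2$.
We apply it to $f(g)=F^\Sigma(x+u)$. By~\eqref{eq:heat}, $\E\nabla^rf(g)=(\Sigma^{1/2})^{\otimes r}\nabla^rF(x)$, and so
\[
\E F^\Sigma(x+u)^2\le N_L(F;x).
\]
Applying this to every partial derivative of $F$ and using the binomial theorem,
\[
\E N_a(F^\Sigma;x+u)\le\sum_{r,r'\ge0}\frac{a^rL^{r'}}{r!\,r'!}\|\nabla^{r+r'}F(x)\|_F^2=N_{a+L}(F;x).
\]
Conditionally on $\mathcal F_{j-1}$, we use this with $F^{Q_{j-1}}$, $\Sigma_j$ and $x_{j-1}$. It gives $\E N_a(F^{Q_j};x_j)\le\E N_{a+L}(F^{Q_{j-1}};x_{j-1})$.
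Starting from $a=0$ and iterating $j$ times proves the lemma.
\end{proof}

\begin{lemma}[The estimated Hessian is accurate]\label{lem:hess}
Let $W_j=\nabla^2H(x_{j-1})$. If $G$ satisfies Proposition~\ref{prop:reg}, then
\[
\E\|\widehat W_j-W_j\|_F\le\Lambda\left(\sqrt n\,\tn{Y-G}+1\right).
\]
\end{lemma}

\begin{proof}
Write $E=Y-G$, $Q=Q_{j-1}$ and $x=x_{j-1}$. By linearity,
\[
\widehat W_j-W_j=\nabla^2H_E^{Q}(x)+\sum_{k\ge1}\frac{(-1/2)^k}{k!}\nabla^2\Delta_Q^kH(x).
\]
For the first term, we apply Lemma~\ref{lem:wick} to each entry of $\nabla^2H_E$.
Since $\|\nabla^pH_E(0)\|_F\le p!\,c_p\,n^{-(p-1)/2}\|E^{(p)}\|_F$, we get $\E\|\nabla^2H_E^Q(x)\|_F^2\le\Lambda n\tn E^2$.

For the second, \eqref{eq:sigma} gives $\|Q\|_F\le J\sqrt{Ln}$. Proposition~\ref{prop:reg}(b) with $l=k+1$ then shows that for $1\le k\le P/2$,
\[
\|\nabla^2\Delta_Q^kH(x)\|_F\le C\rho(x)\,n^{1/2-k}\big(J\sqrt{Ln}\big)^k\le\Lambda\rho(x).
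\]
We conclude by~\eqref{eq:rho}.
\end{proof}

\subsection{The energy of the walk}\label{sec:energy}

\begin{proof}[Proof of Theorem~\ref{thm:frob}]
Fix $G$ satisfying Propositions~\ref{prop:reg} and~\ref{prop:sdp}, and fix any $Y$.

\textbf{Runtime.}
There are $J\le\Lambda$ rounds. Each consists of tensor contractions of order at most $P$, one SDP over $n\times n$ matrices, and one Gaussian sample.
We treat the SDP as solved exactly; a feasible solution within $bn$ of optimal costs only a further $Jb=\delta$ below.

\textbf{Only the Hessian contributes.}
By~\eqref{eq:heat},
\[
\E[H(x_j)\mid\mathcal F_{j-1}]=H(x_{j-1})+\tfrac12\ip{W_j,\Sigma_j}+\sum_{l\ge2}\frac{\Delta_{\Sigma_j}^lH(x_{j-1})}{2^l\,l!}.
\]
By Proposition~\ref{prop:reg}(b) and~\eqref{eq:sigma}, the $l$-th term is at most $C\rho(x_{j-1})\,n^{3/2-l}(Ln)^{l/2}\le\Lambda\rho(x_{j-1})\sqrt n$ in absolute value.
Next, by the Poincar\'e inequality, Proposition~\ref{prop:reg}(a) and~\eqref{eq:rho},
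\[
\E\big(H(x_j)-\E[H(x_j)\mid\mathcal F_{j-1}]\big)^2\le L\,\E\|\nabla H(x_j)\|_2^2\le\Lambda n.
\]
Summing over $j$ and using $H(0)=0$,
\begin{equation}\label{eq:ito}
\E\Big|H(x_J)-\tfrac12\sum_j\ip{W_j,\Sigma_j}\Big|\le\Lambda\sqrt n .
\end{equation}

\textbf{Each step is nearly optimal.}
The matrix $R_j$ is optimal for $\widehat W_j$. Using~\eqref{eq:sigma} twice,
\begin{equation}\label{eq:step}
\tfrac1n\ip{W_j,\Sigma_j}\ge\val_L(W_j,s_j)-2\sqrt{L/n}\,\|\widehat W_j-W_j\|_F .
\end{equation}
By Lemma~\ref{lem:hess}, the last terms have total expectation at most $\Lambda(\tn{Y-G}+n^{-1/2})$.

Let $\mathcal E$ be the event that each of $|x_j|_2^2$, $|s_j|_1$, $|s_j|_2^2$ (for $j\le J$) and $|x_J-y|_2^2$ is within $n^{-1/4}$ of its mean.
By Lemma~\ref{lem:coord}, the means are those of the scalar schedule and the variances are at most $\Lambda/n$. Hence $\Pr[\mathcal E^c]\le\Lambda n^{-1/2}$.
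On $\mathcal E$ we have $|x_j|_2\le3$ for all $j$, so Proposition~\ref{prop:sdp} and~\eqref{eq:good} give
\begin{equation}\label{eq:sum}
\tfrac12\sum_j\val_L(W_j,s_j)\ge\ALG-\delta-CJb-CJn^{-1/8}.
\end{equation}

\textbf{Rounding.}
On $\mathcal E$, Proposition~\ref{prop:reg}(a) gives $|H(x_J)-H(y)|\le Cn|x_J-y|_2\le Cn(\delta+n^{-1/8})$.
Passing from $y$ to $\sigma$ costs $C\sqrt{n\log n}$ in expectation, by Proposition~\ref{prop:reg}(c).
Off $\mathcal E$ we use $|H(\sigma)|\le Cn$.
Combining these bounds with \eqref{eq:ito}, \eqref{eq:step} and~\eqref{eq:sum},
\[
\E\left(\ALG-\tfrac1nH(\sigma)\right)_+\le C\delta+\Lambda\left(\tn{Y-G}+n^{-1/8}\right).
\]
Finally, $\Lambda n^{-1/8}\le\delta$ once $n$ exceeds a large enough power of $1/\delta$.
\end{proof}

\begin{remark}[Spherical models]\label{rem:sphere}
On the sphere $|\sigma|_2=1$, the algorithmic threshold is $\int_0^1\sqrt{\xi''(t)}\,dt$~\cite{Sub21,HS22}.
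Take $\sss_j\equiv J^{-1/2}$ with $J=\lceil C/\delta\rceil$, and output $x_J/|x_J|_2$.
The left side of~\eqref{eq:good} is then a Riemann sum for this integral, and $|x_J|_2^2=1\pm n^{-1/4}$ on $\mathcal E$.
So the same proof gives Theorem~\ref{thm:main} on the sphere.
\end{remark}

\subsection{Robust Max-Cut}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Identify $A$ with its adjacency matrix, and set
\[
\bar d=d(1-d/n),\qquad W=-\bar d^{-1/2}\left(A-\tfrac dn(\vec1\,\vec1^\top-I)\right).
\]
This matrix satisfies the hypotheses of Lemma~\ref{lem:mean} with $\kappa=1/\bar d$.
Define $\widehat W$ in the same way from the corrupted graph, so that $\|\widehat W-W\|_F^2\le4\eps n$.
We run Algorithm~\ref{alg} for $\xi(t)=t^2/2$, with $\widehat W_j=\widehat W$ in every round.

\textbf{Spectrum.}
Write $W=W'+W''$, where $W'$ is obtained by clipping the eigenvalues to $[-3,3]$.
We have $\E|W_{ij}|^r\le\bar d^{1-r/2}/n$ for $r\ge2$, so the usual count of closed walks gives $\E\tr W^{2k}\le n(4^k+C_k/\bar d)$.
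Hence $\E\|W''\|_F^2\le9\,\E\tr(W/3)^{2k}\le9n((4/9)^k+C_k/\bar d)$.
The quantity $\|W''\|_F$ is the distance from $W$ to a convex set, so it concentrates by Talagrand's inequality.
Choosing $k$ and then $d_0$ large, with high probability $\|W''\|_F\le\delta\sqrt n/L$, and in particular $\|W\|_F\le4\sqrt n$.

\textbf{SDP value.}
The entries of $W$ lie in intervals of length $\bar d^{-1/2}$.
By Talagrand's inequality, $\val_L(W,s)$ is within $b$ of its mean except with probability $Ce^{-cb^2n\bar d/L}$.
When $\|W\|_F\le4\sqrt n$, it is $8\sqrt L$-Lipschitz in $\|s\|_\infty$.
So for $d_0$ large, Lemma~\ref{lem:mean} and a union bound over $(C\sqrt L/b)^n$ grid points give $\val_L(W,s)\ge2|s|_1|s|_2-Cb$ for all $s\in[0,1]^n$.

\textbf{Output guarantee.}
We have $\E\,x_J^\top Wx_J=\sum_j\E\ip{W,\Sigma_j}$ exactly.
By~\eqref{eq:step}, Lemma~\ref{lem:coord} and~\eqref{eq:good}, this is at least $2n(\ALG-C\delta-2J\sqrt{L\eps}-o(1))$.
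We choose $\eps$ with $J\sqrt{L\eps}\le\delta$.

As $\sx_J$ is symmetric, both $x_J$ and $y$ have mean zero. Lemma~\ref{lem:coord} gives $\E x_Jx_J^\top\preceq4LI$ and $\E yy^\top\preceq LI$. Thus
\[
|\E\,y^\top Wy-\E\,x_J^\top Wx_J|\le3\,\E\|x_J-y\|_2\|x_J+y\|_2+5L\sqrt n\,\|W''\|_F\le C\delta n .
\]
Since $W$ has zero diagonal, $\E\,\sigma^\top W\sigma=\E\,y^\top Wy$. Also $\E\ip{\vec1,\sigma}^2\le(L+1)n$.
The cut defined by $\sigma$ has size
\[
\tfrac12e(A)+\tfrac14\sqrt{\bar d}\;\sigma^\top W\sigma-\tfrac d{4n}\big(\ip{\vec1,\sigma}^2-n\big),
\]
and the subtracted term has expectation at most $dL/4=o(n\sqrt{\bar d})$. Rescaling $\delta$ completes the proof.
\end{proof}

\subsection{Robust AMP for odd iterations}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
Clip the entries of $Y$ at $2\sqrt{\log(1/\eps)/n}$, and then clip the eigenvalues to $[-3,3]$ to get $\widehat Y$.
The second operation is the Frobenius projection onto a convex set, which contains $X$ with high probability.
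The proof of Proposition~\ref{prop:reg}(d) applies to the off-diagonal entries of $\sqrt nX$, and the diagonal of $X$ has Frobenius norm $O(1)$.
So $E=\widehat Y-X$ satisfies $\|E\|_F^2\le Cn\eps\log\frac1\eps$.

Let $U^t=(u^0,\dots,u^t)$ and $\widehat U^t$ be the concatenated iterates on $X$ and on $\widehat Y$, from the same seed.
By induction, $g\mapsto U^t$ is odd and $(5B)^t$-Lipschitz.
Therefore $f_t(U^t)$ has mean zero, and by the Poincar\'e inequality its covariance is at most $B^2(5B)^{2t}I$. It follows that
\[
\E_g\|Ef_t(U^t)\|_2^2\le B^2(5B)^{2t}\|E\|_F^2 .
\]
Now write
\[
\hat u^{t+1}-u^{t+1}=\widehat Y\big(f_t(\widehat U^t)-f_t(U^t)\big)+\big(h_t(\widehat U^t)-h_t(U^t)\big)+Ef_t(U^t).
\]
The errors $e_t=(\E_g\|\widehat U^t-U^t\|_2^2)^{1/2}$ thus satisfy $e_0=0$ and $e_{t+1}\le5Be_t+(5B)^{t+1}\|E\|_F$.
Hence $e_T\le T(5B)^T\|E\|_F$, as desired.
\end{proof}

\appendix

\section{Characteristics of Hamiltonians, Hessians and Schedules}

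\subsection{Regularity}\label{app:reg}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
By a standard net argument, a $d_1\times\dots\times d_k$ tensor of independent standard Gaussians has injective norm at most $C_k(\sum d_i)^{1/2}$, both in expectation and with probability $1-e^{-\sum d_i}$.
Applied to $G^{(p)}$, this gives the bound $C\sqrt n$.
Applied after merging $l\ge1$ disjoint pairs of modes into modes of dimension $n^2$, it gives $Cn$.
Each derivative of $H$ is a sum of at most $C$ contractions of the tensors $c_pn^{-(p-1)/2}G^{(p)}$ with copies of $x$. This proves (a) and (b).

For (c), let $\bar H(y)=\E H(\sigma)$, where the expectation is over $\sigma$.
Only tuples with a repeated index contribute to $\bar H(y)-H(y)$, and there are at most $p^2n^{p-1}$ of these in degree $p$.
So for fixed $y$ this difference is a centered Gaussian of variance at most $C$.
Given (a), both $H$ and $\bar H$ have partial derivatives at most $Cn$ on the cube.
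A union bound over a grid of mesh $n^{-2}$ gives $\sup_y|\bar H(y)-H(y)|\le C\sqrt{n\log n}$.
Also by (a), flipping $\sigma_i$ changes $H$ by at most $2|\partial_iH(\sigma)|+C$, so the Efron--Stein inequality gives $\Var H(\sigma)\le Cn$.

For (d), we have $\|\clip_\tau Y^{(p)}-\clip_\tau G^{(p)}\|_F^2\le4\tau^2\eps n^p$.
A standard Gaussian $g$ satisfies $\E(|g|-\tau)_+^2\le e^{-\tau^2/2}=\eps^2$.
The function $\|G^{(p)}-\clip_\tau G^{(p)}\|_F$ is $1$-Lipschitz, so it is at most $\eps n^{p/2}+\sqrt n$ with probability $1-e^{-n/2}$.
The triangle inequality finishes the proof.
\end{proof}

\subsection{Value of the step program}\label{app:sdp}

\begin{proof}[Proof of Lemma~\ref{lem:mean}]
Note that $\kappa\ge1/n$, and that $\val_L\ge0$ because $R=I$ is feasible.
Let $\mathcal I=\{k:s_k\ge b\}$. Our $R$ will be block diagonal and equal to the identity off $\mathcal I$.
We may therefore set $s_k=0$ for $k\notin\mathcal I$, which changes $|s|_1|s|_2$ by at most $2b$.
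We may also assume $|s|_2\ge b$, as otherwise the claim is trivial.
From now on, all matrices and sums are restricted to $\mathcal I$.

\textbf{A resolvent with prescribed diagonal.}
Define
\[
u_k=(1-b)\frac{s_k}{|s|_2},\qquad g_k=u_k\sqrt{1-b^4u_k^2}+\mathrm ib^2u_k^2,\qquad m=\frac1n\sum_kg_k,\qquad\zeta_k=m+\frac1{g_k}.
\]
Then $b/2\le u_k\le1/b$, $|g_k|=u_k$, $\frac1n\sum u_k^2=(1-b)^2$, and $\im m=b^2(1-b)^2$.
Since $\im(1/g_k)=-b^2$, every $\zeta_k$ has imaginary part $-\eta$, where $\eta=b^2(1-(1-b)^2)\ge b^3$.
Let $\Gamma=(\diag(\zeta)-W)^{-1}$. It has the form $(M-\mathrm i\eta)^{-1}$ with $M$ real symmetric, so $\|\Gamma\|_{\op}\le1/\eta$ and $0\preceq\im\Gamma\preceq I/\eta$.
We claim that
\begin{equation}\label{eq:local}
\E|\Gamma_{kk}-g_k|^2\le b^{-C}\kappa\qquad\text{for all }k\in\mathcal I.
\end{equation}

Let $\Gamma^{(k)}$ be the resolvent with row and column $k$ removed, and let $w_k$ be column $k$ of $W$ without its diagonal entry.
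The Schur complement formula gives $\Gamma_{kk}=(\zeta_k-w_k^\top\Gamma^{(k)}w_k)^{-1}$, as well as the standard bound $|\tr\Gamma-\tr\Gamma^{(k)}|\le1/\eta$.
Exposing one row at a time, the latter implies $\Var(\tr\Gamma)\le4n/\eta^2$.
By independence, $\E|w_k^\top\Gamma^{(k)}w_k-\frac1n\tr\Gamma^{(k)}|^2\le3\kappa/\eta^2$.
So with $\mu=\frac1n\E\tr\Gamma$ and $g_k'=(\zeta_k-\mu)^{-1}$, and because both denominators have imaginary part at most $-\eta$,
\[
\E|\Gamma_{kk}-g_k'|^2\le C\kappa/\eta^6 .
\]
In particular $\mu=\frac1n\sum g'_k+e$ with $|e|\le C\sqrt\kappa/\eta^3$.
If $|e|>\eta$, then $\kappa\ge\eta^8/C$ and \eqref{eq:local} is trivial.
Otherwise, the identity $\im g_k'=|g_k'|^2(\eta+\im\mu)$ gives
\[
\frac1n\sum_k|g_k'|^2=\frac{\im\mu-\im e}{\eta+\im\mu}\le1.
\]
Now $g_k'-g_k=g_kg_k'(\mu-m)$. Averaging and applying Cauchy--Schwarz yields $|\mu-m|\le(1-b)|\mu-m|+|e|$.
Hence $|\mu-m|\le|e|/b$ and $|g_k'-g_k|\le|e|/(b^2\eta)$, which proves~\eqref{eq:local}.

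\textbf{Objective value.}
Set $R^0=\frac{|s|_2^2}{\im m}\,S^{-1}(\im\Gamma)S^{-1}$.
Since $\im g_k=s_k^2\im m/|s|_2^2\ge b^4/4$, we have $R^0_{kk}=\im\Gamma_{kk}/\im g_k$ and $0\preceq R^0\preceq4b^{-7}I$.
Next, $(W\Gamma)_{kk}=\zeta_k\Gamma_{kk}-1$ and $\zeta_kg_k-1=mg_k$. So by~\eqref{eq:local}, $\frac1n\E\tr(W\Gamma)$ is within $b^{-C}\sqrt\kappa$ of $m^2$.
Taking imaginary parts,
\[
\tfrac1n\E\ip{W,SR^0S}\ge2|s|_2^2\re m-b^{-C}\sqrt\kappa\ge2(1-b)\sqrt{1-b^2}\,|s|_1|s|_2-b^{-C}\sqrt\kappa .
\]

\textbf{Feasibility.}
Let $D$ be diagonal with $D_{kk}=\min(1,(R^0_{kk})^{-1/2})$, and let $R$ be $DR^0D$ with its diagonal entries raised to $1$. Then $R\in\mathcal R_L$.
As $W$ has zero diagonal,
\[
|\ip{W,S(R-R^0)S}|\le2\|W\|_F\,\|R^0\|_{\op}\,\|I-D\|_F .
\]
We have $|1-D_{kk}|\le|R_{kk}^0-1|$ and $\E\|W\|_F^2\le n$. By~\eqref{eq:local} and Cauchy--Schwarz, the right side has expectation at most $nb^{-C}\sqrt\kappa$.
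\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sdp}]
Fix $x$ and $s$, let $q=|x|_2^2$, and let $\Pi$ be the projection onto $x^\perp$.
Differentiating $\E H(x)H(x')=n\xi(\ip{x,x'}/n)$ shows that for $u,v,u',v'\perp x$,
\[
\E\,\nabla^2H(x)[u,v]\,\nabla^2H(x)[u',v']=\tfrac1n\xi''(q)\big(\ip{u,u'}\ip{v,v'}+\ip{u,v'}\ip{v,u'}\big).
\]
So $\Pi\nabla^2H(x)\Pi$ has the law of $\sqrt{\xi''(q)}\,\Pi X\Pi$ with $X\sim\GOE(n)$.
Removing the projections from either matrix is a perturbation of rank at most two and expected operator norm $O(1)$. The diagonal of $X$ has expected Frobenius norm $O(1)$.
Lemma~\ref{lem:mean} with $\kappa=3/n$ therefore gives, for $n\ge b^{-C}$,
\[
\E\val_L(\nabla^2H(x),s)\ge2\sqrt{\xi''(q)}\,|s|_1|s|_2-Cb .
\]
The linear map $G\mapsto\nabla^2H_G(x)$ has norm at most $C/\sqrt n$ from Euclidean to Frobenius norm.
So $\val_L(\nabla^2H(x),s)$ is a $(C\sqrt L/n)$-Lipschitz function of $G$, and it is within $b$ of its mean except with probability $2e^{-cb^2n^2/L}$.

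We take a union bound over $b$-nets for $x$ in $|\cdot|_2$ and for $s$ in $\|\cdot\|_\infty$, of total size $(C/b)^{2n}$.
By Proposition~\ref{prop:reg}(a) with $r=2,3$, moving to the nearest net point changes $S\nabla^2H(x)S$ by at most $Cb$ in operator norm, and hence changes $\val_L$ by at most $Cb$.
The target value also changes by at most $Cb$: the function $r\mapsto\sqrt{\xi''(r^2)}$ is the Euclidean norm of a vector of monomials, so it is Lipschitz on $[0,3]$.
\end{proof}

\subsection{Construction of schedules}\label{app:schedule}

We now prove Proposition~\ref{prop:schedule}.
The first step uses the stochastic representation of~\cite{AC15} and a convex duality in the spirit of~\cite{EMS21,Mou23}.
The second uses the Bass martingale, as in~\cite{BBHK20}.

Let $m$ be a large integer, and put $K=m^2$, $h=1/K$, $t_k=kh$ and $v_k=\xi'(t_k)-\xi'(t_{k-1})>0$.
A \emph{plan} is a sequence of laws of triples $(M_{k-1},g_k,M_k)$, for $k=1,\dots,K$, in which consecutive laws agree on their common variable, and
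\[
M_0=0,\qquad|M_k|\le1,\qquad\E[M_k\mid M_{k-1}]=M_{k-1},\qquad g_k\sim N(0,1)\text{ is independent of }M_{k-1}.
\]
Its \emph{value} is $V=\sum_k\sqrt{v_k}\,\E[M_kg_k]$, and its \emph{variances} are $r_k=\E M_k^2$.
A mixture of plans is a plan, and $V$ and $r_k$ are linear under mixing.

\begin{lemma}[A near-optimal plan]\label{lem:plan}
There is a plan with $V\ge\ALG-h$ and $t_k-2h\le r_k\le t_k$ for all $k$.
\end{lemma}

\begin{proof}
\textbf{Lower bounds on the variances.}
Given $\lambda\in[0,\infty)^K$, let $\gamma=2\lambda_k/v_k$ on $[t_{k-1},t_k)$.
By the Cole--Hopf formula, $\Phi=\Phi_\gamma$ is continuous, and it is even, convex and $1$-Lipschitz in $x$. For $t$ bounded away from $1$, its $x$-derivatives are bounded.
Let $Z_t$ be a Brownian motion run at the clock $\xi'(t)$, and solve
\[
dU_t=\xi''(t)\gamma(t)\,\mathcal M_t\,dt+dZ_t,\qquad U_0=0,\qquad\mathcal M_t=\partial_x\Phi(t,U_t).
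\]
By It\^o's formula and the PDE, $\mathcal M$ is a martingale in $[-1,1]$ with $\mathcal M_0=0$, and $d\Phi(t,U_t)=\frac12\xi''\gamma\mathcal M_t^2\,dt+\mathcal M_t\,dZ_t$.
Letting $t\to1$ in the convexity inequality $\Phi(t,0)\ge\Phi(t,U_t)-\mathcal M_tU_t$ shows that $|U_1|=\mathcal M_1U_1$.
Therefore
\[
\Phi(0,0)=\E|U_1|-\tfrac12\int_0^1\xi''\gamma\,\E\mathcal M_t^2\,dt=\E[\mathcal M_1Z_1]+\tfrac12\int_0^1\xi''\gamma\,\E\mathcal M_t^2\,dt .
\]
The variables $M_k=\mathcal M_{t_k}$ and $g_k=(Z_{t_k}-Z_{t_{k-1}})/\sqrt{v_k}$ form a plan with $V=\E[\mathcal M_1Z_1]$.
Since $\E\mathcal M_t^2$ is nondecreasing, this plan satisfies
\begin{equation}\label{eq:dual}
\ALG\le\Par(\gamma)=V+\tfrac12\int_0^1\xi''\gamma\,(\E\mathcal M_t^2-t)\,dt\le V+\sum_k\lambda_k(r_k-t_{k-1}).
\end{equation}

Suppose that no plan has $V>\ALG-h$ and $r_k-t_{k-1}>-h$ for all $k$.
The vectors $(V,r_1,\dots,r_K)$ form a convex set, so by separation there is a nonzero $(\lambda_0,\lambda)\ge0$ such that every plan satisfies
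\[
\lambda_0V+\sum_{k\ge1}\lambda_k(r_k-t_{k-1})\le\lambda_0(\ALG-h)-h\sum_{k\ge1}\lambda_k .
\]
If $\lambda_0>0$, this contradicts~\eqref{eq:dual} for $\lambda/\lambda_0$.
If $\lambda_0=0$, it fails for the plan that jumps to $\pm1$ in its first step.
So some plan has $V\ge\ALG-h$ and $r_k\ge t_k-2h$ for all $k$.

\textbf{Upper bounds on the variances.}
Call $k$ \emph{low} if $r_k\le t_k$. Both $0$ and $K$ are low. Suppose that $a<a'$ are consecutive low indices with $a'>a+1$.
Glue the triples into a Markov chain, so that the $g_k$ are independent and $(M_k)$ is a martingale.
The steps $a<k\le a'$ contribute $\E[M_{a'}Z]$ to $V$, where $Z=\sum_{a<k\le a'}\sqrt{v_k}\,g_k$ is independent of $M_a$.

Let $M'_{a'}=f(M_a,Z)$, where $f$ is nondecreasing in $Z$ and $(M_a,M'_{a'})$ has the law of $(M_a,M_{a'})$.
Let $M'_k=\E[M'_{a'}\mid M_a,g_{a+1},\dots,g_k]$ for $a\le k\le a'$.
Replacing $M$ by $M'$ on these steps gives a plan, whose value is no smaller by the rearrangement inequality.
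Expanding $f$ in Hermite polynomials, its variances on $[a,a']$ are
\[
r_k'=\sum_{l\ge0}\alpha_l\left(\frac{\xi'(t_k)-\xi'(t_a)}{\xi'(t_{a'})-\xi'(t_a)}\right)^l\qquad\text{with }\alpha_l\ge0 .
\]
This is a convex function of $t_k$, and it is at most $t_k$ at both endpoints. So $r_k'\le t_k$ on $[a,a']$.

Now mix the new plan into the old one, raising its weight until some $k\in(a,a')$ first has $r_k=t_k$.
This preserves the lower bounds on $V$ and on all the $r_k$, and it creates a new low index.
After at most $K$ repetitions every index is low.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:schedule}]
We turn the plan of Lemma~\ref{lem:plan} into a schedule in three steps.

\textbf{Finitely many states.}
Round each $M_k$ to the nearest multiple $\bar M_k$ of $h^2$.
Realize the resulting transition kernels as $\bar M_k=f_k(\bar M_{k-1},g_k)$, with independent $g_k$ and with $f_k$ nondecreasing in $g_k$.
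By rearrangement, this realization does not decrease $\E[\bar M_kg_k]$. Thus
\[
\bar V:=\sum_k\sqrt{v_k}\,\E[\bar M_kg_k]\ge\ALG-Ch,\qquad|\E\bar M_k^2-t_k|\le Ch,\qquad|\E[\bar M_k\mid\bar M_{k-1}]-\bar M_{k-1}|\le2h^2.
\]
Each $f_k(\bar M_{k-1},\cdot)$ is a step function. Our table lists their $K^{O(1)}$ thresholds.

\textbf{Gaussian increments.}
Let $N=K^6$ and $J_0=KN$. Split $[J_0]$ into consecutive blocks $I_1,\dots,I_K$ of length $N$, and put $g_k=N^{-1/2}\sum_{j\in I_k}\sz_j$.
For $j\in I_k$, define
\[
\sss_j=\E[\bar M_k\sz_j\mid\sz_1,\dots,\sz_{j-1}] .
\]
This lies in $[0,1]$ because $f_k$ is monotone and bounded by $1$. It is an explicit sum of $O(K^2)$ Gaussian densities.

Condition on the blocks before $I_k$, and write $f=f_k(\bar M_{k-1},\cdot)=\sum_la_l\mathsf h_l$.
For the $i$-th index $j$ of the block, Gaussian integration by parts gives $\E\sss_j^2=\sum_{l\ge1}a_l^2\frac lN(\frac{i-1}N)^{l-1}$.
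The sum of $\frac lN(\frac{i-1}N)^{l-1}$ over $i\le N$ is a lower Riemann sum for $\int_0^1lt^{l-1}dt$, so it is at least $1-l/N$.
By orthogonality,
\[
\E\Big(f(g_k)-a_0-\sum_{j\in I_k}\sss_j\sz_j\Big)^2\le\sum_la_l^2\min(1,l/N)\le2\sum_la_l^2(1-e^{-l/N})=\E(f(g)-f(g'))^2,
\]
where $g,g'$ are standard Gaussians with correlation $e^{-1/N}$.
Any fixed threshold separates $g$ from $g'$ with probability $O(N^{-1/2})$.
As $f$ is monotone with values in $[-1,1]$, the right side is at most $2\,\E|f(g)-f(g')|\le CN^{-1/2}=Ch^3$.

These residuals are orthogonal across blocks, and the drifts of $\bar M$ sum to at most $2h$. Therefore
\begin{equation}\label{eq:track}
\E(\sx_{kN}-\bar M_k)^2\le Ch^2\quad\text{for all }k,\qquad\text{and so}\qquad|q_j-j/J_0|\le Ch\quad\text{for all }j,
\end{equation}
where the second bound uses that $q_j$ is nondecreasing.
Next, $\sum_{j\in I_k}\E\sss_j=\sqrt N\,\E[\bar M_kg_k]$, and $\sqrt{v_k/h}=\sqrt{\xi''(j/J_0)}+O(\sqrt h)$ for $j\in I_k$.
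By Cauchy--Schwarz, every $I\subseteq[J_0]$ satisfies
\begin{equation}\label{eq:cs}
J_0^{-1/2}\sum_{j\in I}\E\sss_j\le\sqrt{q_{J_0}|I|/J_0}\le C\sqrt{|I|/J_0}.
\end{equation}
Together these give
\begin{equation}\label{eq:linear}
J_0^{-1/2}\sum_{j\le J_0}\sqrt{\xi''(j/J_0)}\;\E\sss_j\ge\bar V-C\sqrt h\ge\ALG-C/m .
\end{equation}

\textbf{Equalizing the step variances.}
To pass from~\eqref{eq:linear} to~\eqref{eq:good} we need $\E\sss_j^2\approx1/J_0$ at each step, whereas \eqref{eq:track} gives this only on average.
We arrange it with a random delay.
Let $D=J_0/m$, let $\theta$ be uniform on $\{0,\dots,D-1\}$, and let $J=J_0+D$.
The new schedule $\tilde\sss$ waits for $\theta$ steps, runs $\sss$ on the next $J_0$ Gaussians, and then stays still.
Its endpoint has the same law as before, so $\E(\tilde\sx_J-\clip_1\tilde\sx_J)^2\le Ch^2$ by~\eqref{eq:track}.
For $D\le j\le J_0$, \eqref{eq:track} also gives
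\[
\E\tilde\sss_j=\frac1D\sum_{j-D<i\le j}\E\sss_i,\qquad
\E\tilde\sss_j^2=\frac{q_j-q_{j-D}}D\ge\frac{1-C/m}{J_0},\qquad
|\tilde q_{j-1}-j/J_0|\le\frac Cm .
\]
Keep only these $j$ in the sum~\eqref{eq:good}, and expand $\E\tilde\sss_j$.
Each $i\in[D,J_0-D]$ appears $D$ times, and each time $\sqrt{\xi''(\tilde q_{j-1})}\ge\sqrt{\xi''(i/J_0)}-C/\sqrt m$.
By~\eqref{eq:cs}, the other indices $i$, of which there are at most $2D$, contribute at most $C/\sqrt m$ to~\eqref{eq:linear}.
So the left side of~\eqref{eq:good} for $\tilde\sss$ is at least $\ALG-C/\sqrt m$.

Finally, append a uniform sign to $\theta$, and multiply the Gaussians by this sign before passing them to $\tilde\sss_j$.
This makes the endpoint symmetric and changes none of the quantities above.
Taking $m=\lceil C\delta^{-2}\rceil$ gives a $\delta$-good schedule with $J\le2m^{14}$.
\end{proof}

\end{document}
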